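\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{ethm}{Theorem}[section]
\newtheorem{prop}[ethm]{Proposition}
\newtheorem{cor}[ethm]{Corollary}
\newtheorem{erem}[ethm]{Note}
\def\findemo{\hfill$\square$\medskip}
\def\CP{\mathbb{C}\mathrm{P}}
\def\Ric{\operatorname{Ric}}
\def\Vol{\operatorname{Vol}}
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}

\title{A sharp volume bound and an Obata-type theorem for symplectic manifolds with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract.} We prove that a closed symplectic $2n$-manifold with a compatible metric of Ricci curvature at least $2(n+1)$ has at most the volume of $\CP^n$, with equality only for the Fubini--Study metric. The almost complex structure need not be integrable. The proof is an exact integral formula for the Green function, whose remainder measures the failure of the K\"ahler Obata equation. It also gives an elementary proof of the volume bound of Fujita and Zhang.}

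\section{Introduction and main results}

Obata \cite{Ob} showed that the round sphere is recognized by the equation $\nabla^2f=-f\cdot\mathrm{Id}$. Molzon and Pinney Mortensen \cite{MP} and Ranjan and Santhanam \cite{RS} found the K\"ahler counterpart. On $\CP^n$ with holomorphic sectional curvature $4$, it reads
\begin{equation}\label{eq:obata}
\nabla^2f=-4f\cdot\mathrm{Id}\ \text{ on }\ \mathrm{Span}(\nabla f,J\nabla f),\qquad
\nabla^2f=-2(1+f)\cdot\mathrm{Id}\ \text{ on its orthogonal complement}.
\end{equation}
Ginoux, Habib, Pilca and Semmelmann \cite{GHPS} allowed the two eigenvalues to be arbitrary and were led to Calabi metrics on line bundles. In all these results the Hessian equation is a hypothesis. Much of the interest of Obata's theorem, however, comes from the fact that his equation is the equality case of sharp inequalities under a lower Ricci bound. We look for the inequality behind (\ref{eq:obata}). It turns out to be the sharp volume bound, and it holds on all closed symplectic manifolds.

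For K\"ahler metrics this bound is known. Berman and Berndtsson \cite{BB} proved that $\CP^n$ has the largest volume among K\"ahler--Einstein Fano manifolds with a suitable $\mathbb C^*$-action. Fujita \cite{Fu} removed the symmetry assumption, and Zhang \cite{Zh} treated all K\"ahler metrics with $\Ric\geq2(n+1)$. Recently Datar and Seshadri \cite{DS} weakened the curvature condition, and Li, Miao and Zhang \cite{LMZ} determined the sharp volume gap. These proofs use complex analysis or algebraic geometry, so they need an integrable complex structure. Bishop's argument with the distance function does not apply either, since relative volume comparison with $\CP^n$ fails under a Ricci bound \cite[Sec.~5]{Liu}.

A metric $g$ is \emph{compatible} with a symplectic form $\omega$ if $\omega=g(J\cdot,\cdot)$ for an orthogonal almost complex structure $J$. The triple $(M,g,J)$ is then called \emph{almost K\"ahler}. Throughout, $M$ is closed and connected of real dimension $2n\geq4$, $\Ric$ is the Riemannian Ricci tensor, and $V_n:=\pi^n/n!$ is the volume of $\CP^n$.

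\begin{ethm}\label{t:main}
Let $(M^{2n},\omega)$ be a closed connected symplectic manifold and let $g$ be a compatible metric with $\Ric\geq2(n+1)g$. Then the following hold:
\begin{enumerate}[i)]
\item $\Vol(M,g)\leq V_n$.
\item Equality holds if and only if $J$ is integrable and $(M,g,J)$ is biholomorphically isometric to $\CP^n$ with the Fubini--Study metric of holomorphic sectional curvature $4$.
\end{enumerate}
\end{ethm}

For Einstein metrics, Theorem \ref{t:main} follows from \cite{Fu} and Sekigawa's integrability theorem \cite{Se}. In general there is no such reduction, since non-integrable perturbations of a K\"ahler metric with $\Ric>0$ still have $\Ric>0$. Nor is the theorem a statement about $c_1(M)$. The twistor spaces of closed hyperbolic manifolds of even dimension at least $6$ are almost K\"ahler, with Chern--Ricci form a positive multiple of $\omega$ \cite{FP}, and their finite coverings have arbitrarily large volume.

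We deduce Theorem \ref{t:main} from an identity that needs no curvature assumption. To our knowledge it is new also for K\"ahler metrics.

\begin{ethm}\label{t:formula}
Let $(M^{2n},g,J)$ be a closed connected almost K\"ahler manifold of volume $V$. Let $p\in M$, let $u$ solve $\Delta u=1-V\delta_p$, and put $\nu:=\nabla u/|\nabla u|$ and $\lambda:=(V/V_n)^{1/(2n-1)}$. Then
\begin{equation}\label{eq:formula}
2n(2n-1)V_n\,\lambda^{2n-2}(1-\lambda)=\int_M\Big(A(|\nabla u|)\big(\Ric(\nu,\nu)-2(n+1)\big)+\mathcal Q\Big)\,dv_g .
\end{equation}
Here $A\colon(0,\infty)\to(0,\infty)$ is an explicit function depending only on $n$, and $\mathcal Q\geq0$ is given by (\ref{eq:Q}) below. If $\mathcal Q$ vanishes identically, then $\nabla_\nu J=0$ and a function of $|\nabla u|$ solves (\ref{eq:obata}) on the regular set of $u$.
\end{ethm}

We record three consequences.

\begin{cor}\label{c:cons}\leavevmode
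\begin{enumerate}[i)]
\item If $[\omega]/\pi$ is an integral class and some compatible metric satisfies $\Ric\geq2(n+1)g$, then $M$ is $\CP^n$ with the Fubini--Study metric.
\item Let $(M^4,g)$ be closed and oriented with $\Ric\geq3g$. Assume that $M$ has a nonzero self-dual harmonic $2$-form of constant length, or that $b_2(M)>0$ and $g$ is formal in the sense of \cite{Ko}. Then $\Vol(M,g)\leq\frac34\Vol(\mathbb S^4)$, with equality only for a Fubini--Study metric.
\item Let $(M^{2n},g,J)$ be closed and almost K\"ahler of volume $V$, and take norms and means with respect to $dv_g/V$. Assume that $\|f-\bar f\|_{2n/(n-1)}\leq C_S\|\nabla f\|_2$ for all Lipschitz functions $f$. If $\varrho\geq0$ is a continuous function with $\Ric\geq(2(n+1)-\varrho)g$, then for every $s>n$
\[(V_n/V)^{1/(2n-1)}\geq1-K(n,s,C_S)\,\|\varrho\|_s .\]
\end{enumerate}
\end{cor}

Part ii) confirms, for these metrics, the expectation stated in \cite{LMZ} that $\CP^2$ attains the second largest volume in dimension four. Part iii) shows that the sharp constant survives when the Ricci bound holds only in an integral sense.

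Our method has two sources. Monotonicity formulas along the level sets of a Green function go back to Colding \cite{Co}; see also \cite{AFM} and, for positive Ricci curvature, \cite{Ma}. The use of a second, K\"ahlerian Bochner formula under a Ricci bound is due to Munteanu \cite{Mu} and Liu \cite{Liu}. We combine the two formulas with weights that are nonlinear functions of $|\nabla u|$, chosen so that the result is exact on $\CP^n$. The terms caused by the non-integrability of $J$ can then be absorbed.

Section \ref{s:prelim} contains the two divergence formulas and the weights. In Section \ref{s:proof} we combine them, check that the remainder is nonnegative, and prove the results above.

\section{Preliminaries}\label{s:prelim}

We write $k:=n-1\geq1$ and $\Delta:=\tr\nabla^2$. For an endomorphism $L$ we put $|L|^2:=\tr(L^tL)$.

\subsection{A divergence formula on almost K\"ahler manifolds}

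The next proposition is the only place where $d\omega=0$ enters. For integrable $J$ it is the $(1,1)$-Bochner formula used in \cite{Liu,Mu}.

\begin{prop}\label{p:kaehler}
Let $u$ be a smooth function on an almost K\"ahler manifold. Put $H:=\nabla^2u$, $H^+:=\frac12(H-JHJ)$ and
\[Y:=(\Delta u)\nabla u-2H^+\nabla u+J(\nabla_{\nabla u}J)\nabla u.\]
Then $\dv Y=(\Delta u)^2-2|H^+|^2+\frac12|\nabla_{\nabla u}J|^2$.
\end{prop}

\noindent{\it Proof:} Identify a $2$-form $\alpha$ with a skew endomorphism by $\alpha(E,F)=g(\alpha E,F)$. The pointwise Hodge--Riemann relation reads
\begin{equation}\label{eq:HR}
\alpha\wedge\alpha'\wedge\frac{\omega^{n-2}}{(n-2)!}=\Big(\frac14\tr(J\alpha)\tr(J\alpha')-\frac12\tr(J\alpha J\alpha')\Big)\frac{\omega^n}{n!}.
\end{equation}
Let $\eta:=\iota_{\nabla u}\omega$. Since $d\omega=0$, we have $d\eta=\mathcal L_{\nabla u}\omega=JH+HJ+\nabla_{\nabla u}J$. Hence
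\[J\circ d\eta=-2H^++J\nabla_{\nabla u}J.\]
The first summand is symmetric and the second is skew. Therefore $\tr(J\,d\eta)=-2\Delta u$ and $\tr\big((J\,d\eta)^2\big)=4|H^+|^2-|\nabla_{\nabla u}J|^2$.

For a $1$-form $\varphi$ and $\alpha=\varphi\wedge\eta$, one has $\tr(J\alpha)=-2\varphi(\nabla u)$ and $\tr(J\alpha J\,d\eta)=-2\varphi\big(J\,d\eta(\nabla u)\big)$. So (\ref{eq:HR}) gives $\varphi\wedge\eta\wedge d\eta\wedge\frac{\omega^{n-2}}{(n-2)!}=\varphi(Y)\frac{\omega^n}{n!}$. This means that
\[\iota_Y\frac{\omega^n}{n!}=\eta\wedge d\eta\wedge\frac{\omega^{n-2}}{(n-2)!}.\]
Differentiate this identity and apply (\ref{eq:HR}) with $\alpha=\alpha'=d\eta$.
\findemo

\subsection{The level sets of the Green function}\label{ss:green}

From now on $u$ is the function of Theorem \ref{t:formula}. It is smooth on $M\setminus\{p\}$ and satisfies $\Delta u=1$ there. In particular its Hessian never vanishes, so its critical set has measure zero. We work on the regular set and put $\tau:=|\nabla u|$ and $\mathcal D:=\{\nu,J\nu\}^\perp$.

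Let $S:=\nabla\nu|_{\nu^\perp}$ be the shape operator of the level sets, with trace $h$, and let $\xi:=\nabla_\nu\nu$. Then
\begin{equation}\label{eq:gradtau}
\nabla\tau=H\nu=\tau(q\nu+\xi),\qquad q:=\frac1\tau-h .
\end{equation}
We decompose
\[\xi=\xi_0J\nu+\xi_1,\qquad SJ\nu=aJ\nu+J\beta,\qquad \xi_1,\beta\in\mathcal D,\]
and put $m:=h-a$. The $\mathcal D$-block of $S$ has the form $\frac m{2k}\mathrm{Id}+S^++S^-$, where $S^+$ is trace-free and commutes with $J$, and $S^-$ anticommutes with $J$.

The endomorphism $\nabla_\nu J$ is skew and anticommutes with $J$. Hence $\zeta:=J(\nabla_\nu J)\nu$ lies in $\mathcal D$. If $N$ denotes the $\mathcal D$-block of $\nabla_\nu J$, then $|\nabla_\nu J|^2=4|\zeta|^2+|N|^2$.

\begin{prop}\label{p:two}
The vector fields $U:=\xi-h\nu$ and $Z:=m\nu-\xi_1-\beta+\zeta$ satisfy $\tau^2U=H\nabla u-\nabla u$ and $\tau^2Z=Y$. Moreover
\begin{align*}
\dv U&=\Ric(\nu,\nu)-2hm+\frac{2k+1}{2k}m^2+2|\beta|^2+|S^+|^2+|S^-|^2,\\
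\dv Z&=2hm-\frac nkm^2-2|S^+|^2-2|\beta|^2-2\langle\xi_1,\beta+\zeta\rangle+2|\zeta|^2+\frac12|N|^2 .
\end{align*}
\end{prop}

\noindent{\it Proof:} The formula for $\tau^2U$ follows from (\ref{eq:gradtau}). Since $U=\nabla_\nu\nu-(\dv\nu)\nu$, the Bochner formula for the vector field $\nu$ gives $\dv U=\Ric(\nu,\nu)+|S|^2-h^2$. Now insert
\[|S|^2=(h-m)^2+2|\beta|^2+\frac{m^2}{2k}+|S^+|^2+|S^-|^2.\]
Next, we have $2H^+\nu=\tau\big((q+a)\nu+\xi_1+\beta\big)$ and
\[2|H^+|^2=\tau^2\Big((q+a)^2+2|\xi_1+\beta|^2+\frac{m^2}k+2|S^+|^2\Big).\]
As $1=\Delta u=\tau(q+a+m)$, this gives $Y=\tau^2Z$. By Proposition \ref{p:kaehler},
\[\tau^{-2}\dv Y=2(q+a)m+m^2-\frac{m^2}k-2|S^+|^2-2|\xi_1+\beta|^2+2|\zeta|^2+\frac12|N|^2.\]
Finally, $\dv Z=\tau^{-2}\dv Y-2\langle q\nu+\xi,Z\rangle$ by (\ref{eq:gradtau}), and the claim follows.
\findemo

\subsection{The model and the weights}\label{ss:model}

For $x\in(0,1)$ we put $P:=1+x+\dots+x^k$ and
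\[v:=\frac x{1-x},\qquad z:=\frac{nx^n}{1-x^n},\qquad \mu:=v^{-1/2},\qquad c:=\frac{v-z}k=\frac{xP'}{kP},\]
\[b:=1-c,\qquad e:=b-c,\qquad \ell:=2nb-1.\]

\begin{prop}\label{p:elem}
We have $0<c<\frac12<b$, $0<e<1$ and $ze\leq kc$.
\end{prop}

\noindent{\it Proof:} We have $kcP=\sum_{j=1}^kjx^j>0$. Summation by parts gives
\[keP=\sum_{j=0}^k(k-2j)x^j=(1-x)\sum_{j=1}^kj(n-j)x^{j-1}>0.\]
Since $z=\frac{nx^n}{(1-x)P}$ and $nx^k\leq P$, we get
\[z\cdot keP=\frac{nx^k}P\sum_{j=1}^kj(n-j)x^j\leq k\sum_{j=1}^kjx^j=k\cdot kcP,\]
which is the last inequality.
\findemo

On $\CP^n$, let $\rho$ be the distance to $p$ and $x=\sin^2\rho$, so that $\mu=\cot\rho$. The ball of radius $\rho$ has volume $V_nx^n$ and boundary area $2nV_nx^n\mu$. Hence $\tau$, $h$ and $m$ take the values
\begin{equation}\label{eq:model}
\tau=\frac1{2z\mu},\qquad h_0:=\mu(v-2k-1),\qquad m_0:=-2k\mu .
\end{equation}
Let a dot denote $-x\frac d{dx}$. Then $\dot v=-v(1+v)$, $\dot z=-z(z+n)$ and $\dot\mu=\frac12(1+v)\mu$. Thus $T:=\dot\tau/\tau=z+n-\frac12(1+v)$. Using $v=z+kc$, we obtain
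\begin{equation}\label{eq:T}
2T=1+v+2kb=z+n+kb=z+\ell+(n+1)c>0 .
\end{equation}
So the first relation in (\ref{eq:model}) is a diffeomorphism between $x\in(0,1)$ and $\tau\in(0,\infty)$.

\emph{On an arbitrary manifold $M$, we use this relation to define $x$ as a function of $\tau=|\nabla u|$.} All the quantities above then become functions of $\tau$. We put $D:=\tau\frac d{d\tau}$, so that $DF=\dot F/T$. The weights are
\[A:=\frac{1-x^n}{x^k}=\frac{nx}z,\qquad C:=cA,\qquad B:=A-C=bA,\qquad w:=Ah_0-Cm_0 .\]
They come from linearizing the volume among metrics of Calabi type, but the proof does not use this.

\begin{prop}\label{p:weights}
Let $q_0:=\frac1\tau-h_0$ and $R:=A\,Dh_0-C\,Dm_0$. Then
\[T\,DA=(z+k)A,\qquad T\,DC=(vb-c)A,\]
\[q_0=2T\mu,\qquad w=A\mu(v-1-2kb),\qquad R=-A\mu(1+v).\]
\end{prop}

\noindent{\it Proof:} The formulas for $DA$, $q_0$ and $w$ follow directly from the definitions. From $kC=(v-z)A$ we get
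\[k\dot C/A=-v(1+v)+z(z+n)+(v-z)(z+k)=kv-(v-z)(1+v)=k(vb-c).\]
Finally, $\dot h_0=-\frac12\mu(1+v)(v+2k+1)$ and $\dot m_0=-k\mu(1+v)$. Hence $TR=-\frac12A\mu(1+v)(1+v+2kb)$, and (\ref{eq:T}) gives the formula for $R$.
\findemo

\section{Proof of the main result}\label{s:proof}

\subsection{A pointwise identity}

Put $\hat h:=h-h_0$ and $\hat m:=m-m_0$, and consider the vector field
\begin{equation}\label{eq:X}
X:=AU+CZ+w\nu=A(\xi-\hat h\nu)+C(\hat m\nu-\xi_1-\beta+\zeta).
\end{equation}

\begin{prop}\label{p:identity}
The vector field $X$ extends smoothly to $M\setminus\{p\}$. On the regular set of $u$,
\[\dv X=A\big(\Ric(\nu,\nu)-2(n+1)\big)+\mathcal Q,\]
where
\begin{equation}\label{eq:Q}
\begin{aligned}
\mathcal Q&:=Q_1+Q_2+eA|S^+|^2+A|S^-|^2+(DA)\xi_0^2+\tfrac12C|N|^2,\\
Q_1&:=(DA)\hat h^2-(2B+DC)\hat h\hat m+\frac{\ell A}{2k}\hat m^2,\\
Q_2&:=(DB)|\xi_1|^2+2B|\beta|^2+2C|\zeta|^2-(2C+DC)\langle\xi_1,\beta\rangle-(2C-DC)\langle\xi_1,\zeta\rangle .
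\end{aligned}
\end{equation}
\end{prop}

\noindent{\it Proof:} The function $\tau^2=\frac{(1-x)P^2}{4n^2x^{2n-1}}$ has a simple zero at $x=1$. So $x$ is a smooth function of $\tau^2\in[0,\infty)$. The same then holds for $A/\tau^2$ and $C/\tau^2$, and for $\tau m_0=-k/z$ and $\tau h_0=(v-2k-1)/(2z)$. By Proposition \ref{p:two},
\[X=\frac A{\tau^2}\big(H\nabla u-\nabla u+\tau h_0\nabla u\big)+\frac C{\tau^2}\big(Y-\tau m_0\nabla u\big),\]
and this is smooth across the critical points of $u$.

By (\ref{eq:gradtau}), any function $F$ of $\tau$ has gradient $(DF)(q\nu+\xi)$. Therefore
\begin{align*}
\dv X={}&A\dv U+C\dv Z+wh+q\,(-h\,DA+m\,DC+Dw)\\
&+(DA)|\xi|^2-(DC)\langle\xi_1,\xi_1+\beta-\zeta\rangle .
\end{align*}
Insert Proposition \ref{p:two}. The terms containing $\xi$, $\beta$, $\zeta$, $S^\pm$ or $N$ add up to $\mathcal Q-Q_1$. For the others, note that $\frac{2k+1}{2k}A-\frac nkC=\frac{\ell A}{2k}$ and $q=q_0-\hat h$. They add up to $A(\Ric(\nu,\nu)-2(n+1))+\Phi$, where
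\[\Phi:=2(n+1)A+\frac{\ell A}{2k}m^2-2Bhm+wh+(q_0-\hat h)(R-\hat h\,DA+\hat m\,DC).\]
For fixed $\tau$, this is a polynomial of degree two in $(\hat h,\hat m)$ whose quadratic part is $Q_1$. We evaluate the lower order terms with Proposition \ref{p:weights}, (\ref{eq:T}) and $\mu^2v=1$. At $\hat h=\hat m=0$,
\begin{align*}
\Phi&=A\mu^2\big[2(n+1)v+2k\ell+(v-2k-1)(v-1+2kb)-(1+v)(1+v+2kb)\big],\\
\partial_h\Phi&=-2Bm_0+w-R-q_0DA=A\mu\big[4kb+(v-1-2kb)+(1+v)-2(z+k)\big],\\
\partial_m\Phi&=\frac{\ell A}km_0-2Bh_0+q_0DC=A\mu\big[-2\ell-2b(v-2k-1)+2(vb-c)\big].
\end{align*}
All three brackets vanish, because $\ell=2(k+1)b-1$, $v=z+kc$ and $b+c=1$. Hence $\Phi=Q_1$.
\findemo

\subsection{Positivity of the remainder}

\begin{prop}\label{p:positive}
For every $\tau>0$, the expression $\mathcal Q$ is a positive definite quadratic form in $(\hat h,\hat m,\xi_0,\xi_1,\beta,\zeta,S^+,S^-,N)$.
\end{prop}

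\noindent{\it Proof:} The functions $A$, $B$, $C$, $e$ and $DA$ are positive, so only $Q_1$ and $Q_2$ need attention. Proposition \ref{p:weights} and (\ref{eq:T}) give
\begin{align*}
T(2B+DC)&=(\ell+2zb)A,& T\,DB&=\big(c(z+1)+k(1-bc)\big)A,\\
T(2C+DC)&=\big(z+kc(1+2b)\big)A,& T(2C-DC)&=\big((n+1)c-ze\big)A .
\end{align*}

The form $Q_1$ is positive definite if $G_1:=2T(z+k)\ell-k(\ell+2zb)^2$ is positive. Insert $2T=z+\ell+(n+1)c$ and use $\ell-4kb^2=-(2kb-1)e$. This gives
\[G_1=\ell\big[k(n+1)c-z(k-1-3kc)\big]-(2kb-1)ez^2 .\]
By Proposition \ref{p:elem}, $0\leq2kb-1\leq\ell$ and $ez^2\leq kcz$. Using $k-2kc=ke$ and then $ze\leq kc$ once more, we obtain
\[G_1\geq\ell\big[k(n+1)c-kze+z\big]\geq\ell\,(2kc+z)>0 .\]

For $Q_2$ we complete the squares in $\beta$ and $\zeta$. The form is positive definite if
\[DB-\frac{(2C+DC)^2}{8B}-\frac{(2C-DC)^2}{8C}>0.\]
After multiplication by $8bT^2/A$, the left-hand side becomes
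\[G_2:=4b(z+n+kb)\big(c(z+1)+k(1-bc)\big)-\big(z+kc(1+2b)\big)^2-\frac bc\big((n+1)c-ze\big)^2 .\]
Since $0\leq ze\leq kc$, the last term is at least $-(n+1)^2bc$. We expand the other two in powers of $z$, using $1-4bc=e^2$:
\begin{align*}
G_2\geq{}&-e^2z^2+(8bc+4kb-2kc)z\\
&+4b(n+kb)\big(c+k(1-bc)\big)-k^2c^2(1+2b)^2-(n+1)^2bc .
\end{align*}
The first line is nonnegative, because $e^2z^2\leq kcz$ and $b>c$. In the second line we use $b\geq\frac12$, $bc\leq\frac14$ and $c(1+2b)=c(3-2c)\leq1$. It follows that
\[G_2\geq(3k+2)\frac{3k}4-k^2-\frac{(k+2)^2}4=k^2+\frac k2-1>0 ,\]
since $k\geq1$.
\findemo

\subsection{Proof of Theorems \ref{t:formula} and \ref{t:main}}

We first compute the flux of $X$ at the pole. Let $r$ be the distance to $p$, and let $\sigma:=2nV_n$ be the volume of the unit sphere $\mathbb S^{2n-1}$. The Green function satisfies $u\sim\frac V{(2n-2)\sigma}r^{2-2n}$ as $r\to0$, see \cite[Ch.~4]{Au}. Thus the rescaled functions $y\mapsto\varepsilon^{2n-2}u(\exp_p\varepsilon y)$ converge to $\frac V{(2n-2)\sigma}|y|^{2-2n}$, locally uniformly on $T_pM\setminus\{0\}$. By interior Schauder estimates they converge in $C^2_{\rm loc}$. Hence, uniformly as $r\to0$,
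\[\nu=-\nabla r+o(1),\qquad \tau\sim\frac1{2n}\Big(\frac\lambda r\Big)^{2n-1},\qquad h\sim-\frac{2n-1}r,\qquad\xi=o(r^{-1}).\]
Moreover $m$ and $\beta$ are $O(r^{-1})$, and $\zeta$ is bounded.

The model relation (\ref{eq:model}) gives $\tau\sim\frac1{2n}x^{\frac12-n}$ as $x\to0$. Therefore $\sqrt x\sim r/\lambda$, and
\[A\sim(\lambda/r)^{2n-2},\qquad c\to0,\qquad h_0\sim-\frac{(2n-1)\lambda}r,\qquad m_0=O(r^{-1}).\]
By (\ref{eq:X}),
\[\langle X,-\nabla r\rangle=\big((2n-1)\lambda^{2n-2}(1-\lambda)+o(1)\big)\,r^{1-2n}.\]
Since $X$ is smooth away from $p$, the divergence theorem yields
\[\lim_{r\to0}\int_{M\setminus B_r(p)}\dv X\,dv_g=(2n-1)\sigma\lambda^{2n-2}(1-\lambda).\]
The function $A$ is integrable on $M$, and $\mathcal Q\geq0$. So (\ref{eq:formula}) follows from Proposition \ref{p:identity} and monotone convergence.

Assume next that $\mathcal Q$ vanishes identically. By Proposition \ref{p:positive}, we have $\xi=0$ and $\nabla_\nu J=0$ on the regular set of $u$. Moreover $S$ has the eigenvalue $a=\mu^{-1}-\mu$ on $J\nu$ and the eigenvalue $-\mu$ on $\mathcal D$. Also $q=q_0=2T\mu$, so that $\nabla F=2\mu\dot F\,\nu$ for every function $F$ of $\tau$. In particular $f:=1-2x$ has gradient $4\mu x\,\nu$. Its Hessian is diagonal, with eigenvalues
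\begin{align*}
4\mu^2x(v-1)&=-4f&&\text{on }\nu,\\
4\mu x(\mu^{-1}-\mu)&=-4f&&\text{on }J\nu,\\
-4\mu^2x&=-2(1+f)&&\text{on }\mathcal D.
\end{align*}
This is (\ref{eq:obata}), and Theorem \ref{t:formula} is proved.

Now let $\Ric\geq2(n+1)g$. The right-hand side of (\ref{eq:formula}) is nonnegative, so $\lambda\leq1$. This is part i) of Theorem \ref{t:main}.

If $\lambda=1$, then $\mathcal Q$ vanishes identically \emph{for every choice of $p$}. The integral curves of $\nu$ are then geodesics along which $J\nu$ is parallel. The Riccati equation for $S$ gives the sectional curvature of the plane spanned by $\nu$ and $J\nu$:
\[\sec(\nu,J\nu)=-\nu(a)-a^2=(\mu^{-1}+\mu)^2-(\mu^{-1}-\mu)^2=4 .\]
Let $E\in T_pM$ be a unit vector. At the point $\exp_p(rE)$, the vector $\nu$ tends to $-E$ as $r\to0$. By continuity, $\nabla_EJ=0$ and $\sec(E,JE)=4$.

Since $p$ and $E$ are arbitrary, $(M,g,J)$ is K\"ahler with constant holomorphic sectional curvature $4$. Its universal covering is therefore $\CP^n$, and the covering is trivial because the volumes agree. The converse is clear, so Theorem \ref{t:main} is proved.
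\findemo

\begin{erem}{\rm
If $\Ric\geq2(n+1)g$, the divergence theorem on $\{u\leq s\}$ shows that
\[s\longmapsto\int_{\{u=s\}}\big(C\hat m-A\hat h\big)\]
is nonnegative and nondecreasing on the regular values of $u$. This monotonicity takes the place of the Bishop--Gromov inequality.}
\end{erem}

\subsection{Proof of Corollary \ref{c:cons}}

i) The volume equals $V_n\int_M([\omega]/\pi)^n$, which is a positive integer multiple of $V_n$. So equality holds in Theorem \ref{t:main}.

ii) A self-dual harmonic $2$-form of constant length $\sqrt2$ is a symplectic form compatible with $g$. Theorem \ref{t:main}, applied to $g/2$, gives $\Vol(M,g)\leq2\pi^2=\frac34\Vol(\mathbb S^4)$, together with the equality case.

Suppose instead that $b_2(M)>0$ and that $g$ is formal, which means that products of harmonic forms are harmonic. For one of the two orientations there is a nonzero self-dual harmonic form $\omega$. Then $\omega\wedge\omega=|\omega|^2dv_g$ is harmonic, so $|\omega|$ is constant and the first case applies.

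iii) Since $V=V_n\lambda^{2n-1}$, formula (\ref{eq:formula}) and H\"older's inequality give
\[2n(2n-1)(1-\lambda^{-1})\leq\|A\|_{s'}\|\varrho\|_s,\qquad s':=\frac s{s-1}<\frac nk .\]
It remains to bound $\|A\|_{s'}$, for which we use the standard truncation argument. Write $|\cdot|$ for the measure $dv_g/V$. Normalize $u$ to have median $0$, and let $f:=\max(-L,\min(u,L))$ with $L>0$. Then $f=L$ near $p$, so
\[\|\nabla f\|_2^2=\frac1V\int_M(L-f)\,dv_g\leq2L.\]
Since $f$ has median $0$, we have $|\bar f|\leq2\|f-\bar f\|_1$, and hence $\|f\|_{2n/k}\leq3C_S\sqrt{2L}$. By Chebyshev's inequality, for every $t>0$,
\[|\{\tau>t\}|\leq|\{|\nabla f|>t\}|+|\{|u|\geq L\}|\leq\frac{2L}{t^2}+\Big(\frac{18C_S^2}L\Big)^{n/k}.\]
The choice $L=t^{2k/(2n-1)}$ gives $|\{\tau>t\}|\leq K(n,C_S)\,t^{-2n/(2n-1)}$. Since $A\leq K(n)\big(1+\tau^{2k/(2n-1)}\big)$ and $s'<n/k$, the norm $\|A\|_{s'}$ is bounded in terms of $n$, $s$ and $C_S$.
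\findemo

Two questions are left unanswered here. We do not know whether a closed symplectic manifold with a compatible metric of positive Ricci curvature always admits a K\"ahler structure. Nor can we remove the constant length assumption from Corollary \ref{c:cons}\,ii). If it could be replaced by $b_2(M)>0$, every closed $4$-manifold with $\Ric\geq3g$ and volume greater than $\frac34\Vol(\mathbb S^4)$ would be homeomorphic to the sphere.

\end{document}
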